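\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Polynomial bounds for chromatic number:\\ excluding an arbitrary disjoint union}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A forest $H$ is \emph{good} if graphs with no induced copy of $H$ have chromatic number bounded by a polynomial in their clique number. Chudnovsky, Scott, Seymour and Spirkl proved that the disjoint union of a good forest and a four-vertex path is good, and Nguyen extended this to the disjoint union of a good forest and a good broom. We prove that the disjoint union of any two good forests is good. Thus the polynomial Gy\'arf\'as--Sumner conjecture reduces to trees, and it holds for every forest with no five-vertex path. More generally, we prove that every graph is self-isolating, answering a question of Chudnovsky, Scott, Seymour and Spirkl. The proof first bounds the fractional chromatic number by counting, and then rounds a fractional colouring by a geometric covering argument.
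\end{abstract}

\section{Introduction}

Graphs are finite and simple, and the graphs in our statements have at least one vertex. We write $\chi$, $\chi_f$ and $\omega$ for chromatic number, fractional chromatic number and clique number. For $X\subseteq V(G)$, we write $\chi(X)$ for $\chi(G[X])$, and similarly for $\omega$. A \emph{copy} of $H$ in $G$ is a vertex set inducing a graph isomorphic to $H$. A graph or vertex set is \emph{$H$-free} if it contains no copy of $H$. Two disjoint vertex sets are \emph{anticomplete} if there is no edge between them. The disjoint union of $H_1$ and $H_2$ is denoted by $H_1\sqcup H_2$.

A class of graphs is \emph{hereditary} if it is closed under taking induced subgraphs. It is \emph{polynomially $\chi$-bounded} if there is a polynomial $f$ such that $\chi(G)\le f(\omega(G))$ for all its members $G$. A forest $H$ is \emph{good} if the class of $H$-free graphs is polynomially $\chi$-bounded. The polynomial form of the Gy\'arf\'as--Sumner conjecture \cite{Gy,Su} asserts that every forest is good. The trees known to be good are those containing no five-vertex path $P_5$, by Scott, Seymour and Spirkl \cite{III}, and $P_5$ itself, by Nguyen \cite{NP5}.

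The original conjecture allows an arbitrary function $f$, and it reduces to trees by an easy induction on $\omega$. That induction loses a factor exponential in $\omega$. Whether a forest with good components must be good has been an open problem \cite{VI,VII,Npure}.

\subsection*{Previous results}

Let $H_1$ be a good forest. Then $H_1\sqcup H_2$ was known to be good in the following cases:
\begin{itemize}
\item $H_2$ is a star (Scott, Seymour and Spirkl \cite{II});
\item $H_2$ is $P_4$, or more generally a good path (Chudnovsky, Scott, Seymour and Spirkl \cite{VI});
\item $H_2$ is a good broom (Nguyen \cite{Npure}).
\end{itemize}
Here a \emph{broom} is obtained from a path by attaching any number of leaves to one end, so the last case contains the other two. For arbitrary good forests $H_1,H_2$, the best bound known for $(H_1\sqcup H_2)$-free graphs was $\chi\le\omega^{O(\log\omega)}$, due to Nguyen, Scott and Seymour \cite{VIII}; see also \cite{Npure}.

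A more general question uses the following notion from \cite{VI}. A graph $H$ is \emph{self-isolating} if for every non-decreasing polynomial $\psi:\mathbb N\to\mathbb N$ there is a polynomial $\phi$ with the following property. Every graph $G$ with $\chi(G)>\phi(\omega(G))$ has a vertex set $A$ with $\chi(A)>\psi(\omega(A))$, such that either $A$ is $H$-free, or $A$ is disjoint from and anticomplete to some copy of $H$. Stars \cite{II}, paths \cite{VI}, complete graphs and complete bipartite graphs \cite{VII} are self-isolating, and the results of \cite{Npure} give the same for brooms. Chudnovsky, Scott, Seymour and Spirkl \cite[Section 2]{VII} asked whether all graphs are self-isolating.

\subsection*{New results}

We settle both questions.

\begin{theorem}\label{thm:good}
A forest is good if and only if each of its components is good.
\end{theorem}

\begin{theorem}\label{thm:iso}
Every graph is self-isolating.
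\end{theorem}

Theorem~\ref{thm:good} replaces $P_4$ in the main theorem of \cite{VI} by an arbitrary good forest. Together with \cite{III,NP5}, it gives new cases of the polynomial Gy\'arf\'as--Sumner conjecture.

\begin{corollary}\label{cor:new}
If every component of a forest is either $P_5$-free or isomorphic to $P_5$, then the forest is good. In particular, every $P_5$-free forest is good.
\end{corollary}

The case of $P_5$-free forests was left open in \cite{Npure}.

Both theorems follow from one quantitative statement. For $T\subseteq V(G)$, put
\[
M(T)=\{v\in V(G): v\text{ has no neighbour in }T\}.
\]
Any vertex of $M(T)\cap T$ is isolated in $G[M(T)]$, so
\begin{equation}\label{eq:M}
\chi(M(T))\le\max\{1,\chi(M(T)\setminus T)\}.
\end{equation}

\begin{theorem}\label{thm:main}
For every integer $h\ge1$ there is a positive integer $C_h$ with the following property. Let $H$ be a graph with $h$ vertices, let $G$ be a graph, and let $p\ge1$. Suppose that
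\begin{itemize}
\item[\rm(a)] $\chi(X)\le p$ for every $H$-free set $X\subseteq V(G)$; and
\item[\rm(b)] $\chi(M(T))\le p$ for every copy $T$ of $H$ in $G$.
\end{itemize}
Then $\chi(G)\le C_h\,p^5\,\omega(G)^{2h(h+1)}$.
\end{theorem}

The exponents are not optimised. In the special case of $(P_4\sqcup P_4)$-free graphs, the bound $\omega^{16}$ of \cite{VI} is better than ours.

\subsection*{Method}

The proof has two independent parts. In Section~\ref{sec:frac}, a counting argument shows that (a) and (b) bound $\chi_f(G)$ by a polynomial in $p$ and $\omega(G)$. In general $\chi$ is not bounded by any function of $\chi_f$, as Kneser graphs show \cite{Lo}. The second part supplies the rounding statement that we need.

\begin{theorem}\label{thm:cover}
There is an absolute constant $C$ with the following property. Let $G$ be a graph, let $q=\chi_f(G)$, and let $h\ge1$ be an integer. Let $\cF$ be a family of nonempty subsets of $V(G)$, each of size at most $h$. Then $V(G)$ is the union of at most
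\[
C h^2q^3\ln^2(2hq)
\]
sets, each of which either contains no member of $\cF$, or equals $M(T)$ for some $T\in\cF$.
\end{theorem}

To prove this, we use a fractional colouring to represent vertices by unit vectors, so that a positive inner product certifies non-adjacency. In Euclidean space, a fractional cover that holds with a margin can be rounded at a cost independent of the dimension and of the number of points. This principle is familiar in learning theory, and was applied to colouring and domination by Bourneuf, Charbit and Thomass\'e \cite{BCT}. Section~\ref{sec:margin} proves the version we need, using the Gaussian perturbation idea behind PAC-Bayesian margin bounds \cite{LS,Mc}. Section~\ref{sec:round} constructs the required fractional cover, using dependent random choice (see \cite{FS}) and the minimax theorem.

\subsection*{Standard facts}

Besides elementary probability, we use the following three facts.

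\begin{itemize}
\item[(F1)] \emph{Fractional colouring.} Let $q=\chi_f(G)$. There is a probability measure $\nu$ on $V(G)$ with $\nu(S)\le1/q$ for every stable set $S$. There is also a random stable set $I$ with $\PP(v\in I)=1/q$ for every vertex $v$.

The first assertion is linear programming duality. For the second, normalising an optimal fractional colouring gives a random stable set containing each $v$ with some probability $p_v\ge1/q$. Now retain each of its vertices $v$ with probability $1/(qp_v)$.

\item[(F2)] \emph{The Motzkin--Straus inequality} \cite{MS}. Two independent samples from any probability measure on $V(G)$ are adjacent with probability at most $1-1/\omega(G)$. Here and below, a vertex is not adjacent to itself.

\item[(F3)] \emph{Von Neumann's minimax theorem.} Let $f_1,\dots,f_m$ be real functions on a finite nonempty set $V$. Suppose that for every probability measure $\lambda$ on $V$, some $j$ satisfies $\sum_v\lambda(v)f_j(v)\ge1$. Then there is a random index $J$ with $\EE f_J(v)\ge1$ for every $v\in V$.
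\end{itemize}

\section{Bounding the fractional chromatic number}\label{sec:frac}

\begin{proposition}\label{prop:frac}
Under the hypotheses of Theorem~\ref{thm:main},
\[
\chi_f(G)\le c_h\,p\,\omega(G)^{\binom{h+1}{2}},
\qquad\text{where } c_h=\left(\binom h2+3\right)h^{\binom h2}.
\]
\end{proposition}

\begin{proof}
Write $\omega=\omega(G)$, take $\nu$ as in (F1), and put $\delta=p/\chi_f(G)$. Every set of chromatic number at most $p$ has $\nu$-measure at most $\delta$. This applies to singletons, to $H$-free sets, and to $M(T)$ for every copy $T$ of $H$.

\medskip\noindent
\textbf{Step 1: edges between large sets.}
For $A,B\subseteq V(G)$, not necessarily disjoint, let
\[
e(A,B)=\sum_{x\in A}\nu(x)\,\nu(N(x)\cap B),
\]
where $N(x)$ is the set of neighbours of $x$. We claim that
\begin{equation}\label{eq:edges}
\nu(A)\nu(B)\le h\,e(A,B)+2\delta.
\end{equation}
This is clear unless $\nu(A),\nu(B)>\delta$, so assume both inequalities. Let
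\[
A_0=\{x\in A:\ \nu(N(x)\cap B)<(\nu(B)-\delta)/h\}.
\]
If $A_0$ contained a copy $T$ of $H$, then
\[
\nu(M(T))\ge\nu(B)-\sum_{x\in T}\nu(N(x)\cap B)>\delta,
\]
which is impossible. So $A_0$ is $H$-free, and $\nu(A_0)\le\delta$. Summing over $x\in A\setminus A_0$ gives
\[
h\,e(A,B)\ge(\nu(A)-\delta)(\nu(B)-\delta)\ge\nu(A)\nu(B)-2\delta,
\]
as claimed.

\medskip\noindent
\textbf{Step 2: adding an edge to a pattern.}
Let $x_1,\dots,x_{h+1}$ be independent samples from $\nu$. Their \emph{pattern} is the graph on $\{1,\dots,h+1\}$ in which $ij$ is an edge exactly when $x_ix_j\in E(G)$. Let $t(F)$ be the probability that the pattern equals $F$. We claim that, for distinct non-adjacent vertices $i,j$ of $F$,
\begin{equation}\label{eq:flip}
t(F)\le h\,t(F+ij)+2\delta.
\end{equation}
Condition on all $x_\ell$ with $\ell\ne i,j$. If their adjacencies disagree with $F$, then both patterns have conditional probability zero. Otherwise, let $A$ be the set of values of $x_i$ whose adjacencies to the conditioned vertices agree with $F$, and define $B$ in the same way for $x_j$. The conditional probability of $F$ is at most $\nu(A)\nu(B)$, and that of $F+ij$ is exactly $e(A,B)$. Thus \eqref{eq:flip} follows by averaging \eqref{eq:edges}.

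\medskip\noindent
\textbf{Step 3: the edgeless pattern is likely.}
We claim that, for every probability measure $\mu$ on $V(G)$, a sequence of $k$ independent samples from $\mu$ is pairwise non-adjacent with probability at least $\omega^{-\binom k2}$.

This is trivial for $k=1$. Assume it holds for $k$, and put $m(x)=\mu(M(\{x\}))$. Then $m(x)>0$ whenever $\mu(x)>0$, and $\sum_x\mu(x)m(x)\ge1/\omega$ by (F2). Condition on the first of $k+1$ samples being $x$, and apply the inductive hypothesis to $\mu$ conditioned on $M(\{x\})$. By convexity, the required probability is at least
\[
\omega^{-\binom k2}\sum_x\mu(x)m(x)^k
\ \ge\ \omega^{-\binom k2}\Big(\sum_x\mu(x)m(x)\Big)^k
\ \ge\ \omega^{-\binom{k+1}2}.
\]
This proves the claim. In particular, the edgeless pattern $F_0$ has $t(F_0)\ge\omega^{-\binom{h+1}2}$.

\medskip\noindent
\textbf{Step 4: conclusion.}
Let $F^*$ consist of a graph isomorphic to $H$ on $\{1,\dots,h\}$ and the isolated vertex $h+1$. If the pattern is $F^*$, then either two of $x_1,\dots,x_h$ coincide, or they form a copy $T$ of $H$ and $x_{h+1}\in M(T)$. Hence $t(F^*)\le\binom h2\delta+\delta$.

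We obtain $F^*$ from $F_0$ by adding at most $\binom h2$ edges, one at a time. If any edge is added then $h\ge2$, and so \eqref{eq:flip} gives $t(F)+2\delta\le h\,(t(F+ij)+2\delta)$ at each addition. Consequently
\[
\omega^{-\binom{h+1}2}\le t(F_0)\le h^{\binom h2}\big(t(F^*)+2\delta\big)\le c_h\delta.
\]
Since $\delta=p/\chi_f(G)$, the proposition follows.
\end{proof}

\section{Covering with a margin}\label{sec:margin}

Fix an integer $h\ge1$. A \emph{test} on a finite-dimensional Euclidean space is a function
\[
\tau(z)=\min_{1\le j\le k}\big(\ip z{w_j}-b_j\big),
\qquad\text{where } 1\le k\le h,\quad \|w_j\|\le1,\quad b_j\in\mathbb R.
\]
For $a\ge1$, put
\[
\Lambda(a)=200\,a\ln(2ha).
\]

\begin{lemma}\label{lem:margin}
Let $(u_x:x\in X)$ be a finite family of vectors of norm at most $1$, and let $\beta,\gamma\in(0,1]$. Let $\tau$ be a random test, taking finitely many values, such that
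\[
\PP\big(\tau(u_x)\ge\gamma\big)\ge\beta\qquad\text{for every }x\in X.
\]
Then there are values $\tau_1,\dots,\tau_n$ of $\tau$, with $n\le\Lambda(\beta^{-1}\gamma^{-2})$, such that every $x\in X$ satisfies $\tau_i(u_x)>0$ for some $i$.
\end{lemma}

\begin{proof}
Put
\[
a=\frac1{\beta\gamma^2},\qquad
n=\lfloor\Lambda(a)\rfloor,\qquad
\varepsilon=\frac1{2n+4h},\qquad
\sigma^2=\frac{\gamma^2}{8\ln(1/\varepsilon)}.
\]
Let $\xi$ be a centred Gaussian vector with covariance $\sigma^2$ times the identity, independent of all tests. Whenever $\|w\|\le1$, the Gaussian tail bound gives
\[
\PP\big(\ip\xi w\ge\gamma/2\big)\le\exp\big(-\gamma^2/(8\sigma^2)\big)=\varepsilon.
\]
Say that a test \emph{accepts} a point if its value there is greater than $\gamma/2$. For a fixed test $\theta$ and a fixed vector $u$, we have:
\begin{itemize}
\item[(i)] if $\theta(u)\ge\gamma$, then $\theta$ fails to accept $u+\xi$ with probability at most $h\varepsilon$;
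\item[(ii)] if $\theta(u)\le0$, then $\theta$ accepts $u+\xi$ with probability at most $\varepsilon$.
\end{itemize}
For (i), apply the tail bound to each $-w_j$. For (ii), apply it to one $w_j$ with $\ip u{w_j}\le b_j$.

Let $Y$ be the set of points of the space that are accepted by $\tau$ with probability at least $\beta/2$. For $x\in X$, define
\[
r_x(\xi)=\PP_\tau\big(\tau\text{ does not accept }u_x+\xi\ \big|\ \tau(u_x)\ge\gamma\big).
\]
By (i), $\EE\,r_x(\xi)\le h\varepsilon$. If $r_x(\xi)\le1/2$ then $u_x+\xi\in Y$. Thus Markov's inequality gives
\begin{equation}\label{eq:Y}
\PP(u_x+\xi\notin Y)\le2h\varepsilon.
\end{equation}

Sample $\tau_1,\dots,\tau_n$ independently with the distribution of $\tau$, and let $R$ be the set of points of $Y$ accepted by none of them. Each fixed point belongs to $R$ with probability at most $(1-\beta/2)^n$. By averaging, we can therefore fix $\tau_1,\dots,\tau_n$ so that
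\begin{equation}\label{eq:R}
\PP(\xi\in R)\le e^{-\beta n/2}.
\end{equation}

We show that these tests work. Suppose instead that some $u=u_x$ satisfies $\tau_i(u)\le0$ for every $i$. By (ii) and \eqref{eq:Y},
\[
\PP(u+\xi\in R)\ge1-2h\varepsilon-n\varepsilon=\frac12.
\]
The density of the law of $u+\xi$ with respect to the law of $\xi$ is
\[
\rho(z)=\exp\left(\frac{\ip uz}{\sigma^2}-\frac{\|u\|^2}{2\sigma^2}\right),
\]
and $\EE[\rho(\xi)^2]=\exp(\|u\|^2/\sigma^2)\le\exp(1/\sigma^2)$. By the Cauchy--Schwarz inequality and \eqref{eq:R},
\[
\frac14\le\big(\EE[\one_R(\xi)\rho(\xi)]\big)^2
\le\PP(\xi\in R)\,\EE[\rho(\xi)^2]
\le\exp\left(-\frac{\beta n}2+\frac{8\ln(1/\varepsilon)}{\gamma^2}\right).
\]
Since $\ln4\le\gamma^{-2}\ln(1/\varepsilon)$, this implies $n\le18a\ln(2n+4h)$.

Now $\ln(2ha)\le ha$, so $2n+4h\le404ha^2\le(2ha)^9$. It follows that $n\le162\,a\ln(2ha)$. But
\[
n>200\,a\ln(2ha)-1>162\,a\ln(2ha),
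\]
a contradiction.
\end{proof}

\section{Rounding a fractional colouring}\label{sec:round}

In this section we prove Theorem~\ref{thm:cover}. Fix $G,q,h,\cF$ as in its statement, and write $V=V(G)$. Call a subset of $V$ \emph{free} if it contains no member of $\cF$.

By (F1), there is a random stable set $I$ with $\PP(v\in I)=1/q$ for every $v\in V$. Let $\cS$ be the set of values that $I$ takes with positive probability. Give $\mathbb R^{\cS}$ the inner product $\ip fg=\EE[f(I)g(I)]$, and for $v\in V$ define $u_v\in\mathbb R^{\cS}$ by
\[
u_v(S)=\sqrt q\,\one[v\in S].
\]
These are unit vectors, and
\begin{equation}\label{eq:kernel}
\ip{u_x}{u_y}=q\,\PP(x,y\in I)=\PP(y\in I\mid x\in I).
\end{equation}
In particular, if $\ip{u_x}{u_y}>0$ then $x$ and $y$ are not adjacent.

We use two kinds of subsets of $V$. First, put $\eta=1/(128hq)$, and for $T\in\cF$ let
\[
M_\eta(T)=\{y\in V:\ \ip{u_x}{u_y}\ge\eta\text{ for every }x\in T\}.
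\]
Second, for $\cE\subseteq\cS$ and $x\in V$, let
\begin{equation}\label{eq:pi}
\pi_\cE(x)=\PP(I\in\cE\mid x\in I)=\sqrt q\,\ip{u_x}{\one_\cE},
\end{equation}
and put
\[
B(\cE)=\{x\in V:\pi_\cE(x)\ge1/2\},\qquad
B^+(\cE)=\{x\in V:\pi_\cE(x)>1/4\}.
\]
Call $\cE$ \emph{cheap} if $B^+(\cE)$ can be covered by at most $\Lambda(512h^2q^2)$ free sets.

Thus $M_\eta(T)$ lies inside $M(T)$ with a margin, and $B(\cE)$ lies inside $B^+(\cE)$ with a margin. The next lemma will give a fractional cover by the smaller sets, which we then round to a cover by the larger ones.

\begin{lemma}\label{lem:key}
For every probability measure $\lambda$ on $V$, at least one of the following holds:
\begin{itemize}
\item some $T\in\cF$ satisfies $\lambda(M_\eta(T))\ge1/(8q)$;
\item some cheap $\cE\subseteq\cS$ satisfies $\lambda(B(\cE))\ge1/2$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that the first outcome fails. We show that the second holds with
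\[
\cE=\{S\in\cS:\ \lambda(S)\ge1/(4q)\}.
\]
We have
\[
\sum_{x\in V}\lambda(x)\big(1-\pi_\cE(x)\big)
=q\sum_{x\in V}\lambda(x)\,\PP(x\in I,\ I\notin\cE)
=q\,\EE\big[\lambda(I)\,\one[I\notin\cE]\big]\le\frac14.
\]
By Markov's inequality, $\lambda(B(\cE))\ge1/2$. In particular $\cE\ne\emptyset$. It remains to prove that $\cE$ is cheap.

For $x\in V$ and $S\in\cE$, define
\[
D_x=\{y\in V:\ \ip{u_x}{u_y}<\eta\},\qquad
A_S=\Big\{x\in V:\ \lambda(S\cap D_x)<\frac{\lambda(S)}{2h}\Big\}.
\]
Each $A_S$ is free. Indeed, if $T\in\cF$ and $T\subseteq A_S$, then
\[
\lambda(M_\eta(T))\ge\lambda(S)-\sum_{x\in T}\lambda(S\cap D_x)\ge\frac{\lambda(S)}2\ge\frac1{8q},
\]
contrary to our supposition. We will cover $B^+(\cE)$ by few of the sets $A_S$.

Let $x\in B^+(\cE)$. By \eqref{eq:kernel},
\[
\EE\big[\lambda(I\cap D_x)\ \big|\ x\in I\big]=\sum_{y\in D_x}\lambda(y)\ip{u_x}{u_y}\le\eta.
\]
So, conditional on $x\in I$, the event $\lambda(I\cap D_x)>8\eta$ has probability at most $1/8$, while the event $I\in\cE$ has probability greater than $1/4$. Also $8\eta=1/(16hq)\le\lambda(S)/(4h)$ for every $S\in\cE$. Since $\PP(x\in I)=1/q$, we obtain
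\begin{equation}\label{eq:drc}
\PP\left(I\in\cE\ \text{ and }\ \lambda(I\cap D_x)\le\frac{\lambda(I)}{4h}\right)\ge\frac1{8q}
\qquad\text{for every }x\in B^+(\cE).
\end{equation}

We now apply Lemma~\ref{lem:margin} in a second Euclidean space, namely $\mathbb R^V$ with its usual inner product. For $x\in V$ and $S\in\cE$, define $d_x,w_S\in\mathbb R^V$ by
\[
d_x(y)=\sqrt{\lambda(y)}\,\one[y\in D_x],\qquad
w_S(y)=-\sqrt{\lambda(y)/\lambda(S)}\,\one[y\in S].
\]
Then $\|d_x\|\le1$ and $\|w_S\|=1$. The test $\tau_S(z)=\ip z{w_S}+\sqrt{\lambda(S)}/(2h)$ satisfies
\[
\tau_S(d_x)=\frac1{\sqrt{\lambda(S)}}\left(\frac{\lambda(S)}{2h}-\lambda(S\cap D_x)\right).
\]
Thus $\tau_S(d_x)>0$ if and only if $x\in A_S$. Moreover, if $\lambda(S\cap D_x)\le\lambda(S)/(4h)$, then
\[
\tau_S(d_x)\ge\frac{\sqrt{\lambda(S)}}{4h}\ge\frac1{8h\sqrt q}.
\]
Choose $S$ with the distribution of $I$ conditioned on $I\in\cE$. By \eqref{eq:drc}, Lemma~\ref{lem:margin} applies to the random test $\tau_S$ and the vectors $(d_x:x\in B^+(\cE))$, with $\beta=1/(8q)$ and $\gamma=1/(8h\sqrt q)$. Hence at most $\Lambda(512h^2q^2)$ of the free sets $A_S$ cover $B^+(\cE)$. So $\cE$ is cheap.
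\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Consider the finite list of functions on $V$ consisting of $8q\,\one_{M_\eta(T)}$ for $T\in\cF$, and $2\cdot\one_{B(\cE)}$ for cheap $\cE\subseteq\cS$. This list does not depend on any measure $\lambda$, and by Lemma~\ref{lem:key} it satisfies the hypothesis of (F3). Hence there are nonnegative weights $\alpha_T$ ($T\in\cF$) and $\alpha'_\cE$ ($\cE$ cheap), together summing to $1$, such that for every $v\in V$,
\[
8q\sum_{T:\ v\in M_\eta(T)}\alpha_T\ +\ 2\sum_{\cE:\ v\in B(\cE)}\alpha'_\cE\ \ge\ 1.
\]
It follows that $V=V_1\cup V_2$, where
\[
V_1=\Big\{v:\sum_{T:\ v\in M_\eta(T)}\alpha_T\ge\frac1{16q}\Big\},\qquad
V_2=\Big\{v:\sum_{\cE:\ v\in B(\cE)}\alpha'_\cE\ge\frac14\Big\}.
\]
We cover each of these sets by applying Lemma~\ref{lem:margin} to the vectors $u_v$ in $\mathbb R^{\cS}$.

Suppose that $V_1\ne\emptyset$. Choose $T\in\cF$ with probability proportional to $\alpha_T$, and use the test
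\[
\tau_T(z)=\min_{x\in T}\ip z{u_x}.
\]
Every $v\in V_1$ satisfies $\tau_T(u_v)\ge\eta$ with probability at least $1/(16q)$. If $\tau_T(u_v)>0$, then $v\in M(T)$ by \eqref{eq:kernel}. Lemma~\ref{lem:margin} therefore covers $V_1$ by at most
\[
\Lambda(16q/\eta^2)=\Lambda(2^{18}h^2q^3)
\]
sets $M(T)$ with $T\in\cF$.

Suppose that $V_2\ne\emptyset$. Choose a cheap $\cE$ with probability proportional to $\alpha'_\cE$, and use
\[
\tau_\cE(z)=\ip z{\one_\cE}-\frac1{4\sqrt q}.
\]
This is a test, since $\|\one_\cE\|^2=\PP(I\in\cE)\le1$. By \eqref{eq:pi}, $\tau_\cE(u_v)=(\pi_\cE(v)-1/4)/\sqrt q$. So every $v\in V_2$ satisfies $\tau_\cE(u_v)\ge1/(4\sqrt q)$ with probability at least $1/4$, and $\tau_\cE(u_v)>0$ exactly when $v\in B^+(\cE)$. Lemma~\ref{lem:margin} covers $V_2$ by at most $\Lambda(64q)$ sets $B^+(\cE)$ with $\cE$ cheap. Each of these is covered by at most $\Lambda(512h^2q^2)$ free sets.

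The total number of sets used is at most
\[
\Lambda(2^{18}h^2q^3)+\Lambda(64q)\,\Lambda(512h^2q^2)\le Ch^2q^3\ln^2(2hq)
\]
for an absolute constant $C$.
\end{proof}

\section{The main theorems and further consequences}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:cover} with $\cF$ the family of copies of $H$ in $G$, and with $q=\chi_f(G)$. By (a) and (b), each set in the resulting cover has chromatic number at most $p$. Since $\ln^2t\le t$ for $t\ge1$,
\[
\chi(G)\le Ch^2\,p\,q^3\ln^2(2hq)\le2Ch^3\,p\,q^4.
\]
Proposition~\ref{prop:frac} now gives $\chi(G)\le2Ch^3c_h^4\,p^5\,\omega(G)^{2h(h+1)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:iso}]
Let $H$ have $h$ vertices, let $\psi:\mathbb N\to\mathbb N$ be a non-decreasing polynomial, and put
\[
\phi(x)=C_h\,(\psi(x)+1)^5\,x^{2h(h+1)}.
\]
Suppose that $G$ has no set $A$ as in the definition of self-isolation. Then every $H$-free set has chromatic number at most $\psi(\omega(G))$, and so does $M(T)\setminus T$ for every copy $T$ of $H$. By \eqref{eq:M}, hypotheses (a) and (b) hold with $p=\psi(\omega(G))+1$. Hence $\chi(G)\le\phi(\omega(G))$.
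\end{proof}

The result on disjoint unions holds for arbitrary graphs, and within any hereditary class.

\begin{theorem}\label{thm:union}
Let $\cC$ be a hereditary class, let $H_1,H_2$ be graphs, and put $h=|V(H_1)|$. Let $f:\mathbb N\to[1,\infty)$ be non-decreasing. Suppose that $\chi(G)\le f(\omega(G))$ for every $G\in\cC$ that is $H_1$-free or $H_2$-free. Then every $(H_1\sqcup H_2)$-free graph $G\in\cC$ satisfies
\[
\chi(G)\le C_h\,f(\omega(G))^5\,\omega(G)^{2h(h+1)}.
\]
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm:main} with $H=H_1$ and $p=f(\omega(G))$. Hypothesis (a) holds because $\cC$ is hereditary and $f$ is non-decreasing. For every copy $T$ of $H_1$, the set $M(T)\setminus T$ is $H_2$-free, so (b) follows from \eqref{eq:M}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:good}]
If $J$ is a component of $H$, then every $J$-free graph is $H$-free. So the components of a good forest are good. Conversely, Theorem~\ref{thm:union}, with $\cC$ the class of all graphs, shows that the disjoint union of two good forests is good. The result follows by induction on the number of components.
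\end{proof}

Corollary~\ref{cor:new} follows at once, since every $P_5$-free tree is good \cite{III} and $P_5$ is good \cite{NP5}.

Theorem~\ref{thm:union} also reduces the question of polynomial $\chi$-boundedness, for any finite set of excluded induced subgraphs, to the connected case. A graph is \emph{$\{H_1,\dots,H_m\}$-free} if it is $H_i$-free for every $i$.

\begin{corollary}
The class of $\{H_1,\dots,H_m\}$-free graphs is polynomially $\chi$-bounded if and only if the class of $\{J_1,\dots,J_m\}$-free graphs is polynomially $\chi$-bounded for every choice of a component $J_i$ of each $H_i$.
\end{corollary}

\begin{proof}
Necessity holds because each of the latter classes is contained in the former. For sufficiency, use induction on the total number of components of $H_1,\dots,H_m$. There is nothing to prove if all are connected. Otherwise, say $H_1=H'\sqcup H''$, and let $\cC$ be the class of $\{H_2,\dots,H_m\}$-free graphs. By induction, the $H'$-free members and the $H''$-free members of $\cC$ form polynomially $\chi$-bounded classes. Now apply Theorem~\ref{thm:union}.
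\end{proof}

Finally, we extend the theorem of \cite{VI} on pairs of excluded graphs. Let $\mathcal B$ be the smallest class of graphs that contains all good forests and is closed under taking disjoint unions and under adding a vertex adjacent to all other vertices. Theorem 1.5 of \cite{VI} states that $\{H_1,H_2\}$-free graphs are polynomially $\chi$-bounded when $H_1\in\mathcal B$ and $H_2$ is either a broom, or the disjoint union of a good forest and some paths.

\begin{corollary}
Let $H_1\in\mathcal B$, and let $H_2$ be a forest in which every component is good or is a broom. Then the class of $\{H_1,H_2\}$-free graphs is polynomially $\chi$-bounded.
\end{corollary}

\begin{proof}
Let $\cC$ be the class of $H_1$-free graphs. For each component $J$ of $H_2$, the $J$-free members of $\cC$ form a polynomially $\chi$-bounded class, either because $J$ is good or by the theorem just quoted. Apply Theorem~\ref{thm:union} repeatedly.
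\end{proof}

\end{document}
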